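\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\J}{\mathfrak{J}}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title[Equidistribution of Kim--Yamauchi lifts]
{Equidistribution of Kim--Yamauchi lifts along horospheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kim--Yamauchi lifts are holomorphic Hecke eigenforms for an exceptional group of type $E_7$. We show that their mass equidistributes as the weight grows, and that it does so on each horosphere $\det\Im Z=y$ separately. The result is unconditional and saves a power of the weight. We deduce that the zero divisors of these forms equidistribute at a polynomial rate.
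\end{abstract}

\maketitle

\section{Introduction}

Arithmetic quantum chaos asks how the mass of an automorphic form is spread out when its eigenvalue or its weight is large. For Hecke--Maass forms on the modular surface, the quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS} is a theorem of Lindenstrauss \cite{Lin} and Soundararajan \cite{Sound}. Holowinsky and Soundararajan \cite{HS} settled the case of holomorphic Hecke eigenforms of weight $k\to\infty$. Lester, Matom\"aki, and Radziwi{\l\l} \cite{LMR} made that result effective, with a saving of a power of $\log k$. Marshall \cite{Marshall} and Nelson \cite{Nelson} treated Hilbert modular forms.

One expects the same behaviour on other arithmetic quotients of Hermitian symmetric domains. For Siegel modular varieties this was conjectured by Cogdell and Luo \cite{CL}. No analogue of Watson's formula is available there, and work on individual forms has concentrated on lifts. Liu \cite{Liu} and Katsurada and Kim \cite{KK} tested the mass of Ikeda lifts against certain degenerate Eisenstein series. J\"a\"asaari, Lester, and Saha \cite{JLS} proved equidistribution of the mass and of the zeros of Saito--Kurokawa lifts under the generalized Riemann hypothesis. For lifts on hyperbolic $4$-manifolds, see de Faveri and Shem-Tov \cite{dFST}.

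A finer question, going back to Hejhal and Rackner \cite{HR} and developed by Young \cite{Young}, is whether equidistribution survives restriction to a thin set such as a closed horocycle. For a holomorphic eigenform on the modular surface, this requires asymptotics for sums of $\lambda_f(n)\lambda_f(n+\ell)$ over intervals of length $\sqrt k$ near $n\asymp k$, and it is open.

We answer both questions for the Ikeda type lifts of Kim and Yamauchi \cite{KY} on the $27$-dimensional exceptional tube domain. We know of no earlier equidistribution theorem for individual eigenforms on this domain, even a conditional one.

\subsection{Equidistribution and decorrelation on horospheres}

Let $\J$ be the real Jordan algebra of $3\times3$ Hermitian matrices over the octonions, and let $\Omega\subset\J$ be the cone of positive definite elements. The exceptional tube domain and its invariant measure are
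\[
 \T=\{Z=X+iY: X\in\J,\ Y\in\Omega\},\qquad \dd\mu=(\det Y)^{-18}\,\dd X\,\dd Y .
\]
Let $\Gamma$ be Baily's arithmetic group \cite{Baily} of type $E_{7,3}$, and put $\mathbb X=\Gamma\backslash\T$. The analogues of closed horocycles are the horospheres
\[
 \mathcal H_y=\{Z\in\T:\det Y=y\},\qquad y>0 .
\]
They carry smooth measures $\mu_y$ with $\mu=\int_0^\infty\mu_y\,\dd y/y$.

Let $k\ge20$ be even, and let $\mathcal B_{k-8}$ be the set of normalized cuspidal Hecke eigenforms of weight $k-8$ for $\SL(2,\mathbb Z)$. To each $f\in\mathcal B_{k-8}$, Kim and Yamauchi attach a nonzero cuspidal Hecke eigenform $\mathcal F_f$ of weight $k$ for $\Gamma$. We put
\[
 \|\mathcal F_f\|^2=\frac1{\mu(\mathbb X)}\int_{\mathbb X}|\mathcal F_f(Z)|^2(\det Y)^k\,\dd\mu,
 \qquad F_f(Z)=\frac{(\det Y)^{k/2}\mathcal F_f(Z)}{\|\mathcal F_f\|},
\]
so that $|F_f|^2$ has mean value $1$ on $\mathbb X$.

\begin{theorem}\label{thm:main}
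There is an absolute constant $\delta>0$ with the following property. Fix a compact set $\mathcal C\subset\T$. Let $k$ be large and $1\le M\le k^\delta$. Let $\psi$ be a smooth function supported in $\mathcal C$ whose partial derivatives in $X$ and $Y$ satisfy
\begin{equation}\label{eq:psi}
 \partial^{\mathbf j}\psi\ll_{\mathbf j}M^{|\mathbf j|}\qquad\text{for every multi-index }\mathbf j .
\end{equation}
Then for all $f,g\in\mathcal B_{k-8}$ and all $y>0$,
\[
 \int_{\mathcal H_y}\psi\,F_f\overline{F_g}\,\dd\mu_y
 =\mathbf 1_{f=g}\int_{\mathcal H_y}\psi\,\dd\mu_y+O(k^{-\delta}).
\]
The implied constant depends only on $\mathcal C$ and on the constants in \eqref{eq:psi}.
\end{theorem}

\begin{remark}
The exponent $\delta$ can be computed from the proof. It is small, and we have not optimized it. The proof uses the explicit Fourier coefficients of $\mathcal F_f$, and it says nothing about eigenforms on $\mathbb X$ that are not lifts of this kind.
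\end{remark}

\subsection{Effective QUE and zero divisors}

Integrating over $y$ gives QUE on $\mathbb X$. Huang \cite{Huang} showed on the modular surface that effective decorrelation of distinct eigenforms extends QUE to their short linear combinations, and the same argument applies here. Consider
\begin{equation}\label{eq:comb}
 F=\sum_{j=1}^Jc_jF_{f_j},\qquad f_1,\dots,f_J\in\mathcal B_{k-8}\text{ distinct},\qquad \sum_{j=1}^J|c_j|^2=1 .
\end{equation}

\begin{theorem}\label{thm:QUE}
For $\psi$ as in Theorem \ref{thm:main} and $F$ as in \eqref{eq:comb},
\[
 \int_\T\psi|F|^2\,\dd\mu=\int_\T\psi\,\dd\mu+O(Jk^{-\delta}).
\]
If $k\to\infty$ and $J=o(k^\delta)$, then $\int_{\mathbb X}\Psi|F|^2\,\dd\mu\to\int_{\mathbb X}\Psi\,\dd\mu$ for every bounded continuous function $\Psi$ on $\mathbb X$.
\end{theorem}

Let $\mathcal Z_F$ be the zero divisor of the holomorphic function $(\det Y)^{-k/2}F$. Let $\omega=-\frac{i}{2\pi}\partial\bar\partial\log\det Y$, which is an invariant K\"ahler form on $\T$.

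\begin{theorem}\label{thm:zeros}
Let $F$ be as in \eqref{eq:comb} with $J\le k^{\delta/2}$. For every smooth compactly supported form $\eta$ of bidegree $(26,26)$ on $\T$,
\[
 \frac1k\int_{\mathcal Z_F}\eta=\int_\T\omega\wedge\eta+O_\eta(k^{-\delta/55}).
\]
\end{theorem}

\subsection{Ideas of the proofs}

As in Luo--Sarnak \cite{LS}, Holowinsky \cite{Hol}, and \cite{JLS}, the Fourier expansion leads to shifted convolution sums. Here they have the form $\sum_Tb_f(T)b_g(T+L)$, where $T$ runs over integral elements of $\Omega$ of size $k$. Restricting to a horosphere confines $\det T$ to an interval of length about $k^{5/2}$ near $k^3$.

The coefficient $b_f(T)$ equals $\lambda_f(\det T)$ unless $T$ has rank at most one modulo some prime. Those $T$ are rare, but their coefficients can be very large, and the relevant modulus can exceed the size of $T$. We count them with the help of the adjoint map, which exchanges large moduli with small ones. This leaves sums of $\lambda_f(\det T)\lambda_g(\det(T+L))$ with congruence conditions of small modulus.

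We estimate these by the circle method. The singular locus of the determinant has codimension $10$, which is too small for Birch's theorem \cite{Birch}. However, Weyl differencing only involves the variety $S_1\times S_2=0$. Its codimension is $19$, and any value above $16$ suffices. On the minor arcs the Hecke eigenvalues enter only through their $\ell^2$-norms, so shortening the range of $\det T$ costs nothing there. On the major arcs, the length $k^{5/2}$ is large enough for Wilton's bound and the convexity bound to save a power of $k$. Finally, equidistribution of expanding unipotent orbits identifies the main term with the Petersson norm.

\subsection{Plan of the paper}

Section \ref{sec:pre} collects the facts we need about $\J$, modular forms, and exponential sums. We sieve the Fourier coefficients in \S\ref{sec:sieve} and evaluate the shifted convolution sums in \S\ref{sec:circle}. The constant in their main term is studied in \S\ref{sec:norm}. The three theorems are proved in \S\S\ref{sec:main}--\ref{sec:zeros}.

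\medskip
\textbf{Notation.}
We write $e(x)=e^{2\pi ix}$, and $\tau(n)$ is the divisor function. For real $x$, $\|x\|$ is the distance from $x$ to $\mathbb Z$. The small number $\varepsilon>0$ may change from line to line, and implied constants may depend on it. Exponents written as $O(1)$ are absolute. Implied constants never depend on $k$, $f$, or $g$.

\section{Preliminaries}\label{sec:pre}

\subsection{The exceptional Jordan algebra}

We refer to \cite[\S2]{KY} and \cite{FK}. An element $T\in\J$ has real diagonal entries $a_1,a_2,a_3$ and octonion entries $x_1,x_2,x_3$, and
\begin{equation}\label{eq:det}
 \det T=a_1\bigl(a_2a_3-N(x_1)\bigr)-a_2N(x_2)-a_3N(x_3)+\tr(x_1x_2x_3).
\end{equation}
Let $\Lambda$ be the lattice of those $T$ with $a_i\in\mathbb Z$ and $x_i$ in Coxeter's order. It is self-dual for the trace form $(\cdot,\cdot)$, and $\det$ has integer coefficients in a basis of $\Lambda$. We put $|T|=(T,T)^{1/2}$ and give $\Lambda$ covolume $1$. For $s>8$ and $Y\in\Omega$,
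\begin{equation}\label{eq:gamma}
\begin{gathered}
 \int_\Omega e^{-(t,Y)}(\det t)^{s-9}\,\dd t=\Gamma_\Omega(s)(\det Y)^{-s},\\
 \Gamma_\Omega(s)=(2\pi)^{12}\Gamma(s)\Gamma(s-4)\Gamma(s-8).
\end{gathered}
\end{equation}
The adjoint $T^\#$ and the cross product are defined by
\begin{gather*}
 \det(T+S)=\det T+(T^\#,S)+(T,S^\#)+\det S,\\
 T\times S=(T+S)^\#-T^\#-S^\#.
\end{gather*}
They preserve $\Lambda$, and $(T^\#)^\#=(\det T)T$. The Hessian of $\det$ at $T$ is $S\mapsto T\times S$, and its third derivative is $(S_1\times S_2,S_3)$.

Over an algebraically closed field, the similitude group of $\det$ has four orbits. They are represented by the diagonal idempotents of rank $0,1,2,3$ and have dimensions $0,17,26,27$. One has $T^\#=0$ exactly when the rank is at most one. Over $\mathbb F_p$ there are $(p^9-1)(p^8+p^4+1)$ elements of rank one. See \cite{Asch}.

\begin{lemma}\label{lem:geom}
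Let $P\ge1$, $m\in\mathbb N$, and $0\ne L\in\Lambda$.
\begin{enumerate}
\item There are $O(P^{35})$ pairs $S_1,S_2\in\Lambda$ with $|S_1|,|S_2|\le P$ and $S_1\times S_2=0$.
\item There are $O(P^{17})$ elements $S\in\Lambda$ with $|S|\le P$ and $L\times S=0$, uniformly in $L$.
\item There are $O(m^{17+\varepsilon})$ classes $T\in\Lambda/m\Lambda$ with $T^\#\equiv0\pmod m$ that are nonzero modulo every prime dividing $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluating the Hessian of \eqref{eq:det} at the idempotents shows that over $\mathbb C$ it has rank $0,10,18,27$ on the four orbits. This gives (2). It also shows that the variety $S_1\times S_2=0$ has dimension
\[
 \max(0+27,\ 17+17,\ 26+9,\ 27+0)=35,
\]
which gives (1).

At an element of rank one, the Hessian has rank $10$ in every characteristic. For $j\ge1$ we have $(T+p^jS)^\#\equiv T^\#+p^j\,T\times S\pmod{p^{j+1}}$. So a class counted in (3) modulo $p^j$ has at most $p^{17}$ lifts that are counted modulo $p^{j+1}$. Hence there are at most $2p^{17j}$ classes modulo $p^j$, and (3) follows.
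\end{proof}

\subsection{Kim--Yamauchi lifts}

Write $f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-9)/2}e(nz)$ and $\lambda_f(p)=\alpha_p+\alpha_p^{-1}$. Deligne's theorem \cite{Del} gives $|\alpha_p|=1$. We set $\lambda_f(x)=0$ for $x\notin\mathbb N$. By \cite[Theorem 1.1]{KY},
\begin{equation}\label{eq:Fourier}
 \mathcal F_f(Z)=\sum_{T\in\Lambda\cap\Omega}b_f(T)(\det T)^{(k-9)/2}e((T,Z)),
 \qquad b_f(T)=\prod_{p\mid\det T}b_{f,p}(T),
\end{equation}
where $b_{f,p}(T)$ is the normalized Siegel series of $T$ evaluated at $\alpha_p$.

The content of a nonzero element of $\Lambda$ is the largest integer dividing it. Let $m(T)$ be the content of $T^\#$. The elementary divisors of $T$ at $p$ have exponents $e_1\le e_2\le e_3$, where $e_1$, $e_1+e_2$, and $v=e_1+e_2+e_3$ are the $p$-adic valuations of the content of $T$, of $m(T)$, and of $\det T$. The Siegel series was computed by Karel \cite{Karel} and put in closed form by Katsurada, Kim, and Yamauchi \cite{KKY}. With the geometric series expanded, the formula reads
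\begin{equation}\label{eq:Karel}
 b_{f,p}(T)=\sum_{i=0}^{e_1}\ \sum_{j=0}^{e_1+e_2-2i}p^{8i+4j}\,\chi_{v-2i-2j}(\alpha_p),
 \qquad \chi_r(\alpha)=\frac{\alpha^{r+1}-\alpha^{-r-1}}{\alpha-\alpha^{-1}} .
\end{equation}
We need only the following consequences. For given $f$ and $p$, the number $b_{f,p}(T)$ is real and depends only on $(e_1,e_2,e_3)$. Moreover,
\begin{equation}\label{eq:local}
 |b_{f,p}(T)|\le(v+1)^3p^{4(e_1+e_2)},
 \qquad b_{f,p}(T)=\lambda_f(p^v)\ \text{ if }p\nmid m(T).
\end{equation}
In particular $|b_f(T)|\le\tau(\det T)^3m(T)^4$. If $\det T$ is squarefree, then $e_2=0$ at every prime, so $b_f(T)=\lambda_f(\det T)$.

\subsection{Sums of Hecke eigenvalues}

We need Wilton's bound with its dependence on the weight (cf.\ \cite{Godber}).

\begin{lemma}\label{lem:Wilton}
For $x\ge1$ and $\theta\in\mathbb R$ we have $\sum_{n\le x}\lambda_f(n)e(n\theta)\ll(kx)^{1/2+\varepsilon}$.
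\end{lemma}

\begin{proof}
Put $h(t)=(te^{1-t})^{(k-9)/2}$ and $z=\theta+i(k-9)/(4\pi x)$ for $x>0$. The quantity
\[
 x^{-1/2}\Bigl|\sum_n\lambda_f(n)h(n/x)e(n\theta)\Bigr|
\]
is a constant multiple of $(\Im z)^{(k-8)/2}|f(z)|$, so it is $\SL(2,\mathbb Z)$-invariant. On the fundamental domain we have $x\ll k$. There Deligne's bound shows that it is $\ll k^\varepsilon x^{-1/2}(1+x/\sqrt k)$ for $x\ge1/2$, and $\ll1$ for $x<1/2$. Thus it is $O(k^\varepsilon)$ everywhere.

Let $x\ge1$ and let $I\subset[x,x(1+k^{-1/2})]$ be an interval. On $I$ the function $1/h(n/x)$ is bounded and monotone. Hence $\sum_{n\in I}e(n\theta)/h(n/x)$ has $L^1$-norm $O(\log 2x)$ on $[0,1]$. Convolving in $\theta$ gives $\sum_{n\in I}\lambda_f(n)e(n\theta)\ll k^\varepsilon x^{1/2+\varepsilon}$. The lemma follows by summing over $x$ in a geometric progression of ratio $1+k^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:RS}
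Let $u,u',q\in\mathbb N$, $\ell=uu'q$, and $a\in\mathbb Z$. The series
\[
 \mathcal D(s)=\sum_{n\ge1}\lambda_f(n/u)\lambda_g(n/u')e(-an/q)n^{-s}
\]
continues holomorphically to $\Re s>1/2$, apart from at most a simple pole at $s=1$. Its residue there is $\ll\ell^{O(1)}k^\varepsilon$, and is zero if $f\ne g$. For $\Re s\ge1/2+\varepsilon$ and $|s-1|\ge1/4$,
\[
 \mathcal D(s)\ll\ell^{O(1)}(k+|s|)^{1/2}|s|^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $n=n_0n_1$ with $n_0\mid\ell^\infty$ and $(n_1,\ell)=1$. Expand $n_1\mapsto e(-an_0n_1/q)$ in Dirichlet characters $\chi$ modulo $\ell$. The sum over $n_0$ converges absolutely and is $O(\ell^\varepsilon)$ for $\Re s\ge1/2$. The sum over $n_1$ is $L(s,f\times g\otimes\chi)/L(2s,\chi^2)$, with the Euler factors at $\ell$ omitted. Since $f$ and $g$ have level one, a pole occurs only if $f=g$ and $\chi$ is principal. The analytic conductor is $\ll\ell^4(k+|s|)^2|s|^2$, and both estimates follow from the convexity bound \cite[Chapter 5]{IK}.
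\end{proof}

\subsection{Weyl's inequality}

Fix a basis $E_1,\dots,E_{27}$ of $\Lambda$. The next lemma combines Weyl differencing with Davenport's shrinking lemma; see \cite[\S2]{Birch} or \cite[Chapters 12--13]{Dav}.

\begin{lemma}\label{lem:Weyl}
Let $d\in\{2,3\}$ and $1\le P\le H$. Let $\phi$ be a real polynomial on $\J$ of degree at most $d$, with $d$-th derivative $D^d\phi$. For any coordinate box $\mathfrak B$ with sides $O(H)$,
\[
 \Bigl|H^{-27}\sum_{T\in\Lambda\cap\mathfrak B}e(\phi(T))\Bigr|^{2^{d-1}}\ll H^\varepsilon P^{-27(d-1)}\mathcal N .
\]
Here $\mathcal N$ is the number of tuples $S_1,\dots,S_{d-1}\in\Lambda$ with $|S_i|\le P$ and
\[
 \|D^d\phi(S_1,\dots,S_{d-1},E_j)\|\le P^{d-1}H^{-d}\qquad(1\le j\le27).
\]
\end{lemma}

\section{Sieving the Fourier coefficients}\label{sec:sieve}

Fix a compact set $\K\subset\Omega$, on which implied constants may depend. Let $\Delta\ge1$, let $I$ be an interval of length $O(1/\Delta)$, and put
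\[
 \mathcal S(H)=\{T\in\Lambda:\ T/H\in\K,\ \det(T/H)\in I\}.
\]
The coefficient of $a_1$ in \eqref{eq:det} is $\gg H^2$ on $H\K$. So once the other coordinates are chosen, $a_1$ lies in an interval of length $O(H/\Delta)$. Therefore, for $m\ll H$ and $T_0\in\Lambda$,
\begin{equation}\label{eq:shell}
 \#\{T\in\mathcal S(H):T\equiv T_0\ (\mathrm{mod}\ m)\}\ll\Bigl(\frac Hm\Bigr)^{27}\Bigl(\frac1\Delta+\frac mH\Bigr).
\end{equation}

\begin{lemma}\label{lem:count}
For $H\gg1$ and $R>0$,
\[
 \sum_{T\in\mathcal S(H),\ m(T)>R}m(T)^8\ll H^{27+\varepsilon}\Bigl(\frac1{\Delta R}+\frac1H\Bigr).
\]
\end{lemma}

\begin{proof}
We first sum over primitive $T$. By Lemma \ref{lem:geom}(3) and \eqref{eq:shell}, those with $m(T)\le H$ contribute
\[
 \ll H^{27+\varepsilon}\sum_{R<m\le H}\frac1{m^2}\Bigl(\frac1\Delta+\frac mH\Bigr)
 \ll H^{27+\varepsilon}\Bigl(\frac1{\Delta R}+\frac1H\Bigr).
\]
Next suppose that $R_1<m(T)\le2R_1$ with $R_1\ge H$. The element $S=T^\#/m(T)$ is primitive, and
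\[
 |S|\ll H_2:=H^2/R_1,\qquad S^\#=\frac{\det T}{m(T)^2}\,T .
\]
Since $T$ is primitive, we get $T=S^\#/m(S)$ and
\[
 m(S)=\frac{\det T}{m(T)^2}\asymp R_2:=H^3/R_1^2 .
\]
Thus $S$ determines $T$. As $R_2\le H_2$, Lemma \ref{lem:geom}(3) shows that the number of such $S$ is
\[
 \ll\sum_{m\asymp R_2}m^{17+\varepsilon}(H_2/m)^{27}\ll H^\varepsilon H_2^{27}R_2^{-9}=H^{27+\varepsilon}R_1^{-9}.
\]
Multiplying by $R_1^8$ and summing over dyadic $R_1\ge H$ gives $O(H^{26+\varepsilon})$. This proves the bound for primitive $T$.

In general, write $T=cT_0$ with $c\ll H$ and $T_0\in\mathcal S(H/c)$ primitive. Then $m(T)=c^2m(T_0)$, so the whole sum is
\[
 \ll\sum_{c\ll H}c^{16}\Bigl(\frac Hc\Bigr)^{27+\varepsilon}\Bigl(\frac{c^2}{\Delta R}+\frac cH\Bigr)
 \ll H^{27+\varepsilon}\Bigl(\frac1{\Delta R}+\frac1H\Bigr).\qedhere
\]
\end{proof}

For $u\in\mathbb N$ with $u\mid\det T$ and $(u,\det T/u)=1$, put
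\[
 \beta_{f,u}(T)=\prod_{p^v\parallel u}\bigl(b_{f,p}(T)-\lambda_f(p^v)\bigr),
\]
and put $\beta_{f,u}(T)=0$ otherwise. The class of $T$ modulo $p^{v+1}$ determines whether $p^v\parallel\det T$, and in that case it determines $(e_1,e_2,e_3)$. Hence $\beta_{f,u}$ is a function on $\Lambda/u^2\Lambda$. By \eqref{eq:local} it is $O(u^5)$. Expanding the product in \eqref{eq:Fourier} gives $b_f(T)=\sum_u\beta_{f,u}(T)\lambda_f(\det T/u)$. We truncate this sum and define
\[
 b_f^U(T)=\sum_{u\le U}\beta_{f,u}(T)\lambda_f(\det T/u).
\]

\begin{proposition}\label{prop:sieve}
If $1\le\Delta\le H^{1/2}$ and $1\le U\le H^{1/4}$, then
\begin{align*}
 \sum_{T\in\mathcal S(H)}\bigl(|b_f(T)|^2+|b_f^U(T)|^2\bigr)&\ll H^{27+\varepsilon}\Delta^{-1},\\
 \sum_{T\in\mathcal S(H)}|b_f(T)-b_f^U(T)|^2&\ll H^{27+\varepsilon}\Delta^{-1}U^{-1/10}.
\end{align*}
\end{proposition}

\begin{proof}
By \eqref{eq:local}, both $b_f(T)$ and $b_f^U(T)$ are $\ll H^\varepsilon m(T)^4$. The first bound follows from Lemma \ref{lem:count} with $R=1/2$.

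For the second, take $R=U^{1/10}$. Lemma \ref{lem:count} handles the terms with $m(T)>R$. Suppose that $m(T)\le R$ and $b_f(T)\ne b_f^U(T)$. Then $\beta_{f,u}(T)\ne0$ for some $u>U$, and by \eqref{eq:local} every prime factor of $u$ divides $m(T)$. Removing prime factors from $u$ one at a time, we find a divisor $u_1\in(U,UR]$ of $\det T$ whose radical is at most $R$. There are $O(RH^\varepsilon)$ such integers $u_1$.

The determinant is linear in $a_1$, and the coefficient $a_2a_3-N(x_1)$ is linear in $a_2$. That coefficient is divisible by $d$ for a proportion at most $\tau(d)/d$ of all $T$. So the proportion of classes modulo $u_1$ with $u_1\mid\det T$ is at most $u_1^{-1}\sum_{d\mid u_1}\tau(d)$. Since $u_1\le H/\Delta$, it follows from \eqref{eq:shell} that the remaining terms contribute
\[
 \ll R^8\cdot R\cdot H^{27+\varepsilon}(\Delta U)^{-1}=H^{27+\varepsilon}\Delta^{-1}U^{-1/10}.\qedhere
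\]
\end{proof}

\section{The circle method}\label{sec:circle}

In this section $k$ is large, and
\[
 H\ge k,\qquad 1\le\Delta\le H^{1/2},\qquad 1\le M\le H^{1/4},\qquad L\in\Lambda,\quad |L|\le M .
\]
Let $w$ be a smooth function supported in $\K$. Let $V$ be a smooth function supported in an interval of length $O(1/\Delta)$ inside a fixed compact subset of $(0,\infty)$. We assume that
\[
 \partial^{\mathbf j}w\ll_{\mathbf j}M^{|\mathbf j|},\qquad V^{(j)}\ll_j(M\Delta)^j .
\]
Our aim is to evaluate
\[
 \Sigma=\sum_{T\in\Lambda}b_f(T)b_g(T+L)\,w(T/H)\,V(\det T/H^3).
\]
The polynomial
\[
 D_L(T)=\det(T+L)-\det T=(T^\#,L)+(T,L^\#)+\det L
\]
is $\ll MH^2\ll H^3/\Delta$ on $H\K$. So after enlarging $\K$ slightly, we can choose an interval $I$ of length $O(1/\Delta)$ such that $T$ and $T+L$ lie in $\mathcal S(H)$ whenever $w(T/H)V(\det T/H^3)\ne0$.

Let $U,Q\ge1$ satisfy $C_0U^{12}\le Q\le H^{1/4}$, where $C_0$ is a large absolute constant. Proposition \ref{prop:sieve} and the Cauchy--Schwarz inequality give
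\begin{equation}\label{eq:trunc}
 \Sigma=\sum_{u,u'\le U}\Sigma_{u,u'}+O\bigl(H^{27+\varepsilon}\Delta^{-1}U^{-1/20}\bigr),
\end{equation}
where
\[
 \Sigma_{u,u'}=\sum_T\beta(T)\lambda_f\Bigl(\frac{\det T}u\Bigr)\lambda_g\Bigl(\frac{\det(T+L)}{u'}\Bigr)w\Bigl(\frac TH\Bigr)V\Bigl(\frac{\det T}{H^3}\Bigr).
\]
The function $\beta(T)=\beta_{f,u}(T)\beta_{g,u'}(T+L)$ is $O(U^{10})$ and is periodic modulo $r=(uu')^2\le U^4$. Put
\begin{gather*}
 E(\alpha,\theta)=\sum_T\beta(T)w(T/H)e\bigl(\alpha\det T+\theta D_L(T)\bigr),\\
 A_1(\theta)=\sum_n\lambda_f(n/u)V(n/H^3)e(-n\theta),\qquad
 A_2(\theta)=\sum_{n\in H^3I}\lambda_g(n/u')e(-n\theta).
\end{gather*}
By orthogonality,
\begin{equation}\label{eq:circle}
 \Sigma_{u,u'}=\int_0^1\!\!\int_0^1E(\alpha,\theta)A_1(\alpha-\theta)A_2(\theta)\,\dd\theta\,\dd\alpha .
\end{equation}
Parseval's identity and Deligne's bound show that
\begin{equation}\label{eq:Parseval}
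 \int_0^1|A_1(\alpha-\theta)A_2(\theta)|\,\dd\theta\ll H^{3+\varepsilon}\Delta^{-1}.
\end{equation}
Let $\mathfrak M\subset\mathbb R/\mathbb Z$ be the union of the arcs $|\alpha-a/q|\le QH^{-3}$ with $q\le Q$ and $(a,q)=1$. These arcs are disjoint and have total measure $O(Q^3H^{-3})$. We begin with their complement.

\begin{lemma}\label{lem:minor}
We have
\[
 \int_{\alpha\notin\mathfrak M}\sup_\theta|E(\alpha,\theta)|\,\dd\alpha\ll(UM)^{O(1)}H^{24+\varepsilon}Q^{-3/8}.
\]
\end{lemma}

\begin{proof}
Write $T=T_0+rT_1$, with $T_0$ running over classes modulo $r$, and remove $w$ by partial summation. At the cost of a factor $(UM)^{O(1)}$, this leaves sums over boxes whose phase has cubic part $\alpha r^3\det T_1$. For $1\le P\le H$, let
\[
 \mathfrak N(P)=\{\alpha:\ \|qr^3\alpha\|\le P^2H^{-3}\text{ for some }1\le q\le C_0P^2\}.
\]
If $\alpha\notin\mathfrak N(P)$, then every pair counted in Lemma \ref{lem:Weyl} has $S_1\times S_2=0$. Indeed, otherwise a nonzero integer $|(S_1\times S_2,E_j)|$ could serve as $q$. So Lemma \ref{lem:geom}(1) gives, uniformly in $\theta$,
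\begin{equation}\label{eq:Weyl3}
 E(\alpha,\theta)\ll(UM)^{O(1)}H^{27+\varepsilon}P^{-19/4}\qquad(\alpha\notin\mathfrak N(P)).
\end{equation}
The set $\mathfrak N(P)$ has measure $O(P^4H^{-3})$. By Dirichlet's theorem it is the whole circle when $P\ge H^{3/4}$. For $P_0=(Q/C_0r^3)^{1/2}\ge1$ we have $\mathfrak N(P_0)\subset\mathfrak M$. Now apply \eqref{eq:Weyl3} on $\mathfrak N(2P)\setminus\mathfrak N(P)$ for $P=2^jP_0\le H^{3/4}$. The integral is then $\ll(UM)^{O(1)}H^{24+\varepsilon}P_0^{-3/4}$, as required.
\end{proof}

For $L\ne0$, the major arcs are controlled by the integral over $\theta$.

\begin{lemma}\label{lem:off}
If $L\ne0$, then the contribution of $\alpha\in\mathfrak M$ to \eqref{eq:circle} is $\ll(UMQ)^{O(1)}H^{26+\varepsilon}$.
\end{lemma}

\begin{proof}
Let $\alpha=a/q+zH^{-3}$ with $q,|z|\le Q$. Write $T=T_0+qrT_1$, and remove the weight $w(t)e(z\det t)$, where $t=T/H$, by partial summation. At the cost of a factor $(UMQ)^{O(1)}$, we are left with sums over boxes whose phase is quadratic, with leading part $\theta(qr)^2(T_1^\#,L)$. Its second derivative is $\theta(qr)^2(L\times S_1,S_2)$.

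Let $1\le P\le H$. By Lemmas \ref{lem:Weyl} and \ref{lem:geom}(2), such a sum is $\ll H^{27+\varepsilon}P^{-5}$ unless $\|q_1(qr)^2\theta\|\le PH^{-2}$ for some $1\le q_1\ll MP$. The exceptional $\theta$ form a set of measure $O(MP^2H^{-2})$. Summing over dyadic $P$, we obtain
\[
 \int_0^1|E(\alpha,\theta)|\,\dd\theta\ll(UMQ)^{O(1)}H^{25+\varepsilon}.
\]
Lemma \ref{lem:Wilton} and partial summation give $A_1(\alpha-\theta)A_2(\theta)\ll M(kH^3)^{1+\varepsilon}\ll MH^{4+\varepsilon}$. It remains to multiply these two bounds by the measure of $\mathfrak M$.
\end{proof}

\begin{lemma}\label{lem:diag}
If $L=0$, then the contribution of $\alpha\in\mathfrak M$ to \eqref{eq:circle} is
\[
 \mathfrak S_{u,u'}H^{27}\int_\Omega w(t)V(\det t)\,\dd t
 +O\Bigl((UM)^{O(1)}\frac{H^{27+\varepsilon}}\Delta\bigl(Q^{-1}+Q^{O(1)}H^{-1/4}\bigr)\Bigr).
\]
The number $\mathfrak S_{u,u'}$ depends only on $f,g,u,u'$, and $Q$. It vanishes if $f\ne g$.
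\end{lemma}

\begin{proof}
Now $E(\alpha,\theta)=E(\alpha,0)$, and the integral of $A_1(\alpha-\theta)A_2(\theta)$ over $\theta$ is
\[
 A(\alpha)=\sum_n\lambda_f(n/u)\lambda_g(n/u')V(n/H^3)e(-n\alpha).
\]
Here we have taken $I$ to contain the support of $V$, as we may. Let $\alpha=a/q+zH^{-3}$ with $q,|z|\le Q$. Comparing the sum over each class modulo $qr$ with an integral, we find that
\begin{equation}\label{eq:major}
 E(\alpha,0)=\sigma(a/q)H^{27}\mathcal J(z)+O\bigl((UMQ)^{O(1)}H^{26}\bigr).
\end{equation}
Here $\sigma(a/q)\ll U^{10}$ is the mean value of $\beta(T)e(a\det T/q)$ on $\Lambda/qr\Lambda$, and
\[
 \mathcal J(z)=\int_\Omega w(t)e(z\det t)\,\dd t\ll_j(1+|z|/M)^{-j}.
\]
The last bound holds because the gradient of $\det$ does not vanish on $\K$.

The Mellin transform of $\xi\mapsto V(\xi)e(-z\xi)$ is $\ll\Delta^{-1}(1+|s|/(MQ\Delta))^{-3}$ in vertical strips. Apply Mellin inversion to $A(\alpha)$, and move the contour to $\Re s=1/2+\varepsilon$. Lemma \ref{lem:RS} gives
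\begin{equation}\label{eq:A}
 A(\alpha)=\rho(a/q)H^3\widehat V(z)+O\bigl((UMQ)^{O(1)}H^{2+\varepsilon}\Delta^{1/2}\bigr),
\end{equation}
where $\rho(a/q)$ is the residue in that lemma and $\widehat V(z)=\int V(\xi)e(-z\xi)\,\dd\xi\ll1/\Delta$. Note that $H^2\Delta^{1/2}\le H^{11/4}/\Delta$.

We insert \eqref{eq:major}, using \eqref{eq:Parseval} for the error, and then insert \eqref{eq:A}. Up to an admissible error, the major arcs contribute
\[
 \mathfrak S_{u,u'}H^{27}\int_{-Q}^Q\mathcal J(z)\widehat V(z)\,\dd z,
 \qquad \mathfrak S_{u,u'}=\sum_{q\le Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\sigma(a/q)\rho(a/q).
\]
We have $\mathfrak S_{u,u'}\ll(UQ)^{O(1)}k^\varepsilon$. So the bound for $\mathcal J$, with $j$ a large absolute constant, allows us to extend the integral to $\mathbb R$. By Fourier inversion it then equals $\int w(t)V(\det t)\,\dd t$.
\end{proof}

\begin{proposition}\label{prop:shift}
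There are absolute constants $\delta_0,C>0$, and for each $f$ a number $\m_f$ depending only on $f$, such that
\[
 \Sigma=\mathbf 1_{f=g}\mathbf 1_{L=0}\,\m_fH^{27}\int_\Omega w(t)V(\det t)\,\dd t+O\bigl(M^CH^{27-\delta_0}\Delta^{-1}\bigr).
\]
\end{proposition}

\begin{proof}
Combine \eqref{eq:trunc}--\eqref{eq:Parseval} with Lemmas \ref{lem:minor}--\ref{lem:diag}, noting that $H^{26}\le H^{27-1/2}/\Delta$. For an absolute constant $C\ge12$, the total error is
\[
 \ll\frac{H^{27+\varepsilon}}\Delta\Bigl(U^{-1/20}+(UM)^C\bigl(Q^{-3/8}+Q^CH^{-1/4}\bigr)\Bigr).
\]
Take $Q=H^{1/(8C)}$ and $U=Q^{1/(8C)}$. This proves the formula with $\m_f$ replaced by $\m_f(H)=\sum_{u,u'\le U}\mathfrak S_{u,u'}$, which depends only on $f$ and $H$.

To remove the dependence on $H$, take $f=g$, $L=0$, and $\Delta=M=1$. Fix $w,V\ge0$ with $\int w(t)V(\det t)\,\dd t>0$. For $H\le H'\le2H$, the same sum $\Sigma$ can be written with the parameter $H'$ by dilating $w$ and $V$. Comparing the two evaluations gives $\m_f(H')-\m_f(H)\ll H^{-\delta_0}$. Hence $\m_f(H)$ has a limit $\m_f$ as $H\to\infty$, and $\m_f(H)=\m_f+O(H^{-\delta_0})$.
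\end{proof}

\section{The Petersson norm}\label{sec:norm}

In this section we keep $k$ fixed and let $H\to\infty$. Take $\Delta=1$ in Proposition \ref{prop:shift}, and choose $V$ with $V(\det t)=1$ on the support of $w$. For each $w\in C_c^\infty(\Omega)$ we obtain
\begin{equation}\label{eq:mean}
 H^{-27}\sum_Tb_f(T)b_g(T)w(T/H)\longrightarrow\mathbf 1_{f=g}\,\m_f\int_\Omega w(t)\,\dd t .
\end{equation}

\begin{lemma}\label{lem:norm}
We have $\m_f=(4\pi)^{3k}\|\mathcal F_f\|^2/\Gamma_\Omega(k)$. Lifts of distinct eigenforms are orthogonal.
\end{lemma}

\begin{proof}
Let $\mathcal F=\sum_fc_f\mathcal F_f$ and $b=\sum_fc_fb_f$, with $c_f\in\mathbb C$. The real translations of $\T$ form a horospherical subgroup for the dilations $Z\mapsto Z/H$. By mixing, the expanding translates of its compact orbit $\J/\Lambda$ equidistribute; this is Margulis's thickening argument (cf.\ \cite{EM}). The function $(\det Y)^k|\mathcal F|^2$ is bounded and continuous on $\mathbb X$. So for each $Y\in\Omega$,
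\[
 \det(Y/H)^k\int_{\J/\Lambda}|\mathcal F(X+iY/H)|^2\,\dd X\longrightarrow\|\mathcal F\|^2 .
\]
Let $\nu_H$ be the measure with mass $H^{-27}|b(T)|^2$ at each point $T/H$. By Parseval's identity and \eqref{eq:gamma}, the last limit says that
\[
 \int_\Omega e^{-4\pi(t,Y)}(\det t)^{k-9}\,\dd\nu_H(t)\longrightarrow
 \frac{(4\pi)^{3k}\|\mathcal F\|^2}{\Gamma_\Omega(k)}\int_\Omega e^{-4\pi(t,Y)}(\det t)^{k-9}\,\dd t .
\]
By the continuity theorem for Laplace transforms, $\nu_H$ converges vaguely on $\Omega$ to $(4\pi)^{3k}\|\mathcal F\|^2\Gamma_\Omega(k)^{-1}\dd t$. By \eqref{eq:mean}, it also converges to $\sum_f|c_f|^2\m_f\,\dd t$. Both claims follow, since the $c_f$ are arbitrary.
\end{proof}

Katsurada, Kim, and Yamauchi \cite{KKY} express $\|\mathcal F_f\|^2$ exactly through values of $L(s,\sym^2f)$. We need only a lower bound, and it follows quickly from \S\ref{sec:circle}.

\begin{lemma}\label{lem:lower}
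We have $\m_f\gg1/\log k$.
\end{lemma}

\begin{proof}
Fix $w\ge0$ that is positive at the identity. Lemma \ref{lem:minor} and \eqref{eq:major} apply with $L=0$ and $\beta=r=1$. In this case $\sigma(a/q)\ll q^{-19/8+\varepsilon}$. To see this for large $q$, use Lemma \ref{lem:Weyl} with $q$ in place of $H$ and with $P$ a small multiple of $\sqrt q$, so that only pairs with $S_1\times S_2=0$ are counted. It follows that, uniformly in $n$,
\begin{gather*}
 \sum_{\det T=n}w(T/H)=H^{24}\bigl(\mathfrak S(n)\widehat{\mathcal J}(n/H^3)+o(1)\bigr),\\
 \mathfrak S(n)=\sum_{q\ge1}\sum_{\substack{a\bmod q\\(a,q)=1}}\sigma(a/q)e(-an/q).
\end{gather*}
Here $\widehat{\mathcal J}$ is the density of the image of $w(t)\,\dd t$ under $\det$, so it is positive near $1$.

The series $\mathfrak S(n)$ converges absolutely and is the product of the local densities of $\det T=n$. By the bound for $\sigma$, the density at $p$ is $1+O(p^{-5/4})$. It is also at least $p^{-10}$, because we can solve for $a_1$ whenever $p\nmid a_2a_3-N(x_1)$. Thus $\mathfrak S(n)\gg1$.

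Now keep only the terms of \eqref{eq:mean} with $\det T$ squarefree and close to $H^3$. For a small absolute $c>0$, this gives
\[
 \m_f\gg\lim_{x\to\infty}\frac1x\sum_{\substack{x<n\le(1+c)x\\ n\text{ squarefree}}}\lambda_f(n)^2
 \gg\operatorname*{Res}_{s=1}\prod_p\Bigl(1+\frac{\lambda_f(p)^2}{p^s}\Bigr)\gg L(1,\sym^2f),
\]
by Rankin--Selberg theory and Deligne's bound. Finally, $L(1,\sym^2f)\gg1/\log k$ by \cite{HL}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We may assume that $\mathcal H_y$ meets $\mathcal C$, so that $y\asymp1$. Let $\Omega_1=\{Y_1\in\Omega:\det Y_1=1\}$ and write $Y=y^{1/3}Y_1$. Define the measure $\nu$ on $\Omega_1$ by $(\det Y)^{-9}\dd Y=\dd\nu(Y_1)\,\dd y/y$. Then $\dd\mu_y=y^{-9}\dd X\,\dd\nu(Y_1)$. The linear automorphisms of $\Omega$ that preserve $\det$ act transitively on $\Omega_1$ and preserve $\nu$.

Fix a small $\varepsilon>0$ and put $M_1=Mk^\varepsilon$. We may assume that $M_1\le k^{1/4}$.

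\subsection{Unfolding}

For $L\in\Lambda$ and $S,Y\in\Omega$, put
\begin{align*}
 \psi_L(Y)&=\int_\J\psi(X+iY)e(-(L,X))\,\dd X,\\
 W(S,Y)&=\frac{(4\pi)^{3k}}{\Gamma_\Omega(k)}(\det S)^{k-9}(\det Y)^ke^{-4\pi(S,Y)} .
\end{align*}
By \eqref{eq:gamma}, $\int_\Omega W(S,Y)\,\dd S=1$. By \eqref{eq:Fourier} and Lemma \ref{lem:norm}, the integral in the theorem is $\sum_{L\in\Lambda}\mathcal I_L$, where
\begin{equation}\label{eq:unfold}
\begin{gathered}
 \mathcal I_L=\frac{y^{-9}}{\sqrt{\m_f\m_g}}\sum_{T,\,T+L\in\Lambda\cap\Omega}b_f(T)b_g(T+L)\,\mathcal W_L(T),\\
 \mathcal W_L(S)=\int_{\Omega_1}\psi_L(Y)\sqrt{W(S,Y)W(S+L,Y)}\,\dd\nu(Y_1).
\end{gathered}
\end{equation}

On a compact set, $(\det Y)^k$ varies by a bounded factor over any ball of radius $1/k$. The mean value inequality on such a ball gives
\begin{equation}\label{eq:sup}
 |F_f(Z)|^2\ll k^{54}.
\end{equation}
Integration by parts gives $\psi_L\ll_j(1+|L|/M)^{-j}$. Since $\mathcal I_L$ pairs $\psi_L$ with a Fourier coefficient of $F_f\overline{F_g}$, we get $\mathcal I_L\ll_jk^{54}(1+|L|/M)^{-j}$. So the terms with $|L|>M_1$ contribute $O(k^{-1})$. From now on $|L|\le M_1$.

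\subsection{The weight function}

Put
\[
 \Phi(t,Y)=4\pi(t,Y)-\log\det(4\pi t)-\log\det Y-3 .
\]
Then
\begin{equation}\label{eq:W}
 W(kt,Y)=c_k(\det t)^{-9}e^{-k\Phi(t,Y)},\qquad c_k=\frac{(k/e)^{3k}}{k^{27}\,\Gamma_\Omega(k)}\asymp k^{-27/2}.
\end{equation}
The function $\Phi$ has positive definite Hessian in each variable. It takes its minimum value $0$ when $t=(4\pi Y)^{-1}$. Hence, for $Y$ in a fixed compact set,
\[
 \Phi(t,Y)\gg\min(d,d^2),\qquad d=|t-(4\pi Y)^{-1}| ,
\]
and also $(\det t)^{-9}e^{-9\Phi(t,Y)}\ll1$. The same lower bound for $\Phi$ holds with $t$ and $Y$ interchanged.

Let $\K\subset\Omega$ be a compact neighbourhood of $\{(4\pi\Im Z)^{-1}:Z\in\mathcal C\}$. Define
\[
 w_L(t)=\psi_L\bigl((4\pi t)^{-1}\bigr),\qquad K(\det S)=\int_{\Omega_1}W(S,Y)\,\dd\nu(Y_1).
\]
The integral depends only on $\det S$, by the invariance of $\nu$. The function $w_L$ is supported in $\K$, and $\partial^{\mathbf j}w_L\ll M^{|\mathbf j|}$. We claim that
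\begin{equation}\label{eq:approx}
 \mathcal W_L(S)=\Bigl(w_L(S/k)+O\bigl(M_1k^{-1/2+\varepsilon}\bigr)\mathbf 1_\K(S/k)\Bigr)K(\det S)
 +O\bigl((k+|S|)^{-100}\bigr).
\end{equation}

Indeed, let $t=S/k$. By the bounds for $\Phi$, those $Y$ with $|t-(4\pi Y)^{-1}|>k^{-1/2+\varepsilon}$ contribute $O((k+|S|)^{-100})$ to $\mathcal W_L(S)$. When $t\in\K$, the same is true of their contribution to $K(\det S)$, because $\nu$ has polynomial growth. For the remaining $Y$ we may assume that $t\in\K$. Then $\psi_L(Y)=w_L(t)+O(Mk^{-1/2+\varepsilon})$. Also $\nabla_t\Phi\ll k^{-1/2+\varepsilon}$ on the segment from $t$ to $t+L/k$, so that
\[
 W(S+L,Y)=W(S,Y)\bigl(1+O(M_1k^{-1/2+\varepsilon})\bigr).
\]
This proves \eqref{eq:approx}.

To compute $K$, take $t$ in \eqref{eq:W} to be a multiple of the identity. With $s=4\pi(\xi y)^{1/3}$, we get
\[
 K(k^3\xi)=c_k\,\xi^{-9}\,(se^{1-s})^{3k}\int_{\Omega_1}e^{-ks(\tr Y_1-3)}\,\dd\nu(Y_1).
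\]
The function $\tr Y_1-3$ is nonnegative and proper on the $26$-dimensional manifold $\Omega_1$. Its only zero is a nondegenerate minimum at the identity. So for $s\asymp1$, the integral and all its derivatives in $s$ are $O(k^{-13})$. Put $\xi_0=(4\pi)^{-3}y^{-1}$ and $V_0(\xi)=k^{53/2}K(k^3\xi)$. For $\xi\asymp1$ we obtain
\[
 V_0^{(j)}(\xi)\ll_jk^{j/2},\qquad V_0(\xi)\ll e^{-ck(\xi-\xi_0)^2},
\]
for some $c>0$. Let $\Delta=k^{1/2-\varepsilon}$. Let $V$ be the product of $V_0$ with a smooth cutoff at scale $1/\Delta$ that equals $1$ for $|\xi-\xi_0|\le1/\Delta$. Then $w_L$ and $V$ satisfy the hypotheses of \S\ref{sec:circle}, with $H=k$ and with $M_1$ in place of $M$. Moreover, \eqref{eq:approx} remains true when $K(\det S)$ is replaced by $k^{-53/2}V(\det S/k^3)$.

\subsection{Completion of the proof}

Insert \eqref{eq:approx} into \eqref{eq:unfold}. The last error term in \eqref{eq:approx} is harmless, since $b_f(T)\ll|T|^9$. We bound the other error term with Proposition \ref{prop:sieve}, and we evaluate the main term with Proposition \ref{prop:shift}. Using Lemma \ref{lem:lower} and $k^{-53/2}k^{27}/\Delta=k^\varepsilon$, we find that
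\[
 \mathcal I_L=\mathbf 1_{f=g}\mathbf 1_{L=0}\,y^{-9}k^{1/2}\int_\Omega w_0(t)V(\det t)\,\dd t
 +O\Bigl(k^{4\varepsilon}\bigl(M_1k^{-1/2}+M_1^Ck^{-\delta_0}\bigr)\Bigr).
\]
To identify the main term, integrate \eqref{eq:approx} with $L=0$ over $S\in\Omega$. Since $W(\cdot,Y)$ has integral $1$, this gives
\[
 k^{1/2}\int_\Omega w_0(t)V(\det t)\,\dd t=\int_{\Omega_1}\psi_0(Y)\,\dd\nu(Y_1)+O\bigl(M_1k^{-1/2+\varepsilon}\bigr).
\]
The integral on the right equals $y^9\int_{\mathcal H_y}\psi\,\dd\mu_y$.

There are $O(M_1^{27})$ values of $L$, and $M_1\le k^{\delta+\varepsilon}$. So the total error is $O(k^{-\delta})$ once $\delta$ and $\varepsilon$ are small enough in terms of $\delta_0$ and $C$. This proves Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:QUE}}\label{sec:QUE}

Integrate Theorem \ref{thm:main} against $\dd y/y$ over the bounded range of $y$ for which $\mathcal H_y$ meets $\mathcal C$. Expanding $|F|^2$ as in \cite[\S6]{Huang}, we obtain
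\[
 \int_\T\psi|F|^2\,\dd\mu=\sum_j|c_j|^2\int_\T\psi\,\dd\mu+O\Bigl(k^{-\delta}\Bigl(\sum_j|c_j|\Bigr)^2\Bigr).
\]
The first assertion follows, since $(\sum_j|c_j|)^2\le J$.

Every $\Psi\in C_c^\infty(\mathbb X)$ is the $\Gamma$-periodization of some $\psi\in C_c^\infty(\T)$. So if $J=o(k^\delta)$, the measures $|F|^2\mu$ converge vaguely to $\mu$ on $\mathbb X$. By the orthogonality in Lemma \ref{lem:norm}, they all have total mass $\mu(\mathbb X)$. Hence the convergence also holds against bounded continuous functions. \qed

\section{Proof of Theorem \ref{thm:zeros}}\label{sec:zeros}

We use a quantitative form of the potential theoretic argument of Shiffman and Zelditch \cite{SZ} and Rudnick \cite{Rud}; see also \cite{LMR,Marshall,JLS}. Put $\varphi=k^{-1}\log|F|^2$. The Poincar\'e--Lelong formula gives
\[
 \frac1k\int_{\mathcal Z_F}\eta-\int_\T\omega\wedge\eta=\frac i{2\pi}\int_\T\varphi\,\partial\bar\partial\eta .
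\]
So it suffices to bound the $L^1$-norm of $\varphi$ on the support of $\eta$. We work in a fixed compact neighbourhood $\mathcal C$ of that support. By \eqref{eq:sup}, the positive part of $\varphi$ is $O(k^{-1}\log k)$ on $\mathcal C$.

Let $r=k^{-\delta/110}$, and cover the support of $\eta$ by $O(r^{-54})$ Euclidean balls of radius $r$. Let $B$ be one of them. Apply Theorem \ref{thm:QUE} with $M=1/r$ to a bump function on $B$. Since $Jk^{-\delta}=o(r^{54})$, we get $\int_B|F|^2\,\dd\mu\gg r^{54}$. Hence there is a point $Z_0\in B$ with $\varphi(Z_0)\ge-O(1/k)$.

Let $B'\supset B$ be the ball of radius $2r$ about $Z_0$. The function $\varphi-\log\det Y$ is subharmonic, and $\log\det Y$ is smooth. So the mean of $\varphi$ over $B'$ is at least $\varphi(Z_0)-O(r^2)\ge-O(r^2)$. Together with the bound for the positive part, this yields
\[
 \int_B|\varphi|\le2\int_{B'}\max(\varphi,0)-\int_{B'}\varphi\ll r^{56}.
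\]
Summing over the balls gives the bound $O(r^2)=O(k^{-\delta/55})$. \qed

\end{document}
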